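\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\parskip \medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\FF{\mathcal{F}}
\def\EE{\mathcal{E}}
\def\RR{\mathcal{R}}
\def\KK{\mathcal{K}}
\def\dist{\operatorname{dist}}
\newcommand{\1}[1]{{\mathbf 1}{\{#1\}}}
\newcommand{\ind}{\mathbf 1}

\begin{document}

\title{Collapse of the once reinforced random walk\\ on graphs roughly isometric to $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The strongly once-reinforced random walk on $\Z^d$ is conjectured to collapse: it should be recurrent, and after $n$ steps its range should fill a region of diameter $n^{1/(d+1)}$. We prove that this behavior does occur, in every dimension $d\ge2$, on a graph of bounded degree roughly isometric to $\Z^d$, and that it occurs there for all sufficiently weak reinforcement. We identify the shape of the range and the profile of the local times, up to an error which vanishes with the reinforcement. In particular, the transience theorem of Elboim and Kozma is not stable under rough isometries. On $\Z^d$ itself, where the conjecture remains open, we show that the speed is zero for every reinforcement.

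MSC 2020 \emph{subject classifications:} 60K35.
\end{abstract}

\section{Introduction}

\subsection{General overview}

In the once-reinforced random walk (ORRW) of Davis \cite{Dav}, the weight of an edge is multiplied by $1+\delta$ when the edge is first crossed, and never changes afterwards. The main open problem about this model concerns large $\delta$. Sidoravicius and Beffara conjectured that the walk on $\Z^d$ is then recurrent in every dimension. Its range is predicted to be a solid aggregate, with about $n^{d/(d+1)}$ sites at time $n$ and a deterministic shape; see \cite{Bef,Koz,OBHB}. We call this the \emph{collapsed phase}.

The model is well understood on trees \cite{DKL,KS,CKS}. Recurrence on ladders was studied by Sellke \cite{Sel06} and Vervoort \cite{Ver}. Kious, Schapira and Singh \cite{KSS} proved recurrence and a shape theorem on all cylinders $\Z\times\Gamma$, for $\delta$ large in terms of $|\Gamma|$. In higher dimensions the known results are transience statements and lower bounds on the range. For small $\delta$ the walk is transient on non-amenable graphs, by Collevecchio and Tarr\`es \cite{CT}, and on $\Z^d$ with $d\ge6$, by Elboim and Kozma \cite{EK}. Bou-Rabee and Peres \cite{BP} showed that the range on $\Z^d$ has at least order $n^{d/(d+1)}$ sites, for every $\delta\ge0$. To our knowledge, neither recurrence nor the matching upper bound had been proved on any graph roughly isometric to $\Z^d$ with $d\ge2$.

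We prove recurrence, the upper bound and a shape theorem on such a graph, for every $d\ge2$. This does not settle the conjecture. Our graph is not $\Z^d$, and the collapse comes from an interaction between weak reinforcement and local geometry. The graph is obtained by replacing each edge of $\Z^d$ with a fixed asymmetric finite graph, oriented away from the origin. Simple random walk does not notice the asymmetry, since its trace on $\Z^d$ is again simple random walk. The reinforced walk does, because each first crossing acts on it as a kick of size $\delta$ in the opposite direction. We compute the mean direction of first crossings by electrical network methods, and show that the asymmetry can be chosen so that the kicks point inwards on average.

The closest earlier work is the shape theorem of Bou-Rabee, Nguyen, Peres and Singh \cite{BNPS} for Kozma's centrally excited walk. In that model an inward drift at first visits is part of the definition. From \cite{BNPS} we take the representation of local times as a potential, and the conical profile is the one found there. Here no drift is prescribed. The kicks have both signs and depend on the whole past, and on partially explored links we only have a lower bound on their average. We therefore replace the contact point argument of \cite{BNPS} by an energy identity, and we exclude long tentacles by an iteration in the style of De Giorgi. Our basic martingale is that of Vervoort \cite{Ver}, also used in \cite{KSS}, applied to general test functions.

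\subsection{Model and results}

Let $G$ be a locally finite connected graph with positive initial weights $w(e)$, and let $\delta>-1$. Write $E_n$ for the set of unoriented edges crossed up to time $n$, and $\FF_n=\sigma(X_0,\dots,X_n)$. The ORRW $(X_n)_{n\ge0}$ is defined by
\begin{equation}\label{def}
\bP[X_{n+1}=u\mid\FF_n]=\frac{w(\{X_n,u\})\,\big(1+\delta\1{\{X_n,u\}\in E_n}\big)}{W_n},\qquad u\sim X_n,
\end{equation}
where $W_n$ is the normalizing sum. Unless weights are mentioned, $w\equiv1$. The walk is \emph{recurrent} if almost surely it visits every vertex infinitely often, and \emph{transient} if almost surely it visits every vertex finitely often. We set $\RR_n:=\{X_0,\dots,X_n\}$ and $L_n(v):=\#\{k<n:X_k=v\}$.

\begin{theorem}\label{theo1}
For every $d\ge2$ there exist a graph $G$ of bounded degree, roughly isometric to $\Z^d$, and positive constants $\delta_0,c,C$ with the following property. For every $\delta\in(0,\delta_0)$ the ORRW on $G$ is recurrent, and almost surely for all large $n$,
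$$c\Big(\frac n\delta\Big)^{\frac d{d+1}}\le|\RR_n|\le C\Big(\frac n\delta\Big)^{\frac d{d+1}},\qquad
c\Big(\frac n\delta\Big)^{\frac 1{d+1}}\le\max_{k\le n}\dist(X_0,X_k)\le C\Big(\frac n\delta\Big)^{\frac 1{d+1}}.$$
For every $\delta\in(-\delta_0,0)$ the ORRW on $G$ is transient.
\end{theorem}

We now describe the graphs. A \emph{pattern} is a finite connected weighted graph $H$ with two distinguished vertices $H^-\neq H^+$, its \emph{terminals}. Multiplying all weights by a constant does not affect \eqref{def}, so we assume that the effective conductance between the terminals is one. Let $|x|$ be the $\ell^1$ norm on $\Z^d$. The network $G(d,H)$ is obtained by replacing each edge $\{x,y\}$ of $\Z^d$, where $|y|=|x|+1$, by a copy $J$ of $H$ with terminals $J^-=x$ and $J^+=y$. These copies are called \emph{links}. We set $|J|:=|J^-|$, and $|v|:=|J|$ for a non-terminal vertex $v$ of $J$. The walk starts at the origin, and $\pi(v)$ denotes the total initial weight of the edges at $v$.

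In Section \ref{sec:ratchet} we define a class of patterns called \emph{ratchets}, together with an explicit constant $\beta=\beta(d,H)>0$. The simplest ratchet is a path of two edges, the one at $H^-$ being four times heavier than the other. In that case $G(d,H)$ is just $\Z^d$ with every edge subdivided once. There are also ratchets with equal weights. Let $w(H)$ be the total weight of $H$, and put
\begin{equation}\label{rn}
r_n:=\left(\frac{(d+1)!}{2^{d+1}\,d\,\beta\,w(H)}\cdot\frac n\delta\right)^{\frac1{d+1}}.
\end{equation}

\begin{theorem}\label{theo2}
Let $d\ge2$, let $H$ be a ratchet and let $\varepsilon\in(0,1)$. There exists $\delta_0>0$ such that for every $\delta\in(0,\delta_0)$ the ORRW on $G(d,H)$ satisfies, almost surely for all large $n$,
$$\{v:|v|\le(1-\varepsilon)r_n\}\ \subseteq\ \RR_n\ \subseteq\ \{v:|v|\le(1+\varepsilon)r_n\}$$
and
$$\max_v\Big|\frac{L_n(v)}{\pi(v)}-\beta\delta\,(r_n-|v|)_+\Big|\ \le\ \varepsilon\delta r_n .$$
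\end{theorem}

\begin{remark}\emph{
For $d\ge3$, simple random walk on the graph of Theorem \ref{theo1} is transient. The type of the ORRW thus changes exactly at $\delta=0$. For $d\ge6$, comparison with \cite{EK} shows that recurrence under weak reinforcement is not invariant under rough isometries, and neither is the growth exponent of the range.}
\end{remark}

\begin{remark}\emph{
For fixed $\delta$, Theorem \ref{theo2} determines the shape only up to the error $\varepsilon$. We do not prove that the rescaled range converges, and we do not treat large $\delta$ on $G(d,H)$.}
\end{remark}

Our last result concerns the usual lattice and holds for all parameters. It rules out ballistic behavior and rests on the lattice symmetries.

\begin{theorem}\label{theo3}
For every $d\ge2$ and every $\delta>-1$, the ORRW on $\Z^d$ satisfies $X_n/n\to0$ almost surely.
\end{theorem}

\subsection{Organization of the paper}
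Section \ref{sec:network} deals with the unreinforced network $G(d,H)$ and constructs the test functions that we need. Ratchets are defined and exhibited in Section \ref{sec:ratchet}. Section \ref{sec:estimates} contains the estimates on the reinforced walk, the central one being Proposition \ref{prop:drift} on the direction of first crossings. Theorems \ref{theo1} and \ref{theo2} are proved in Section \ref{sec:proofs}. Theorem \ref{theo3} is proved in Section \ref{sec:speed}, which is independent of the rest.

\section{Random walks on the network $G=G(d,H)$}\label{sec:network}

\subsection{Notation}
Until the end of Section \ref{sec:proofs}, we assume $|\delta|\le1/2$, and $c,C$ denote positive constants depending only on $d$ and $H$. Any further dependence is shown by a subscript. We write $\|\cdot\|$ for the Euclidean norm. For a function $f$ on the vertices of $G$ and an oriented edge $e=(u,v)$, let
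$$\nabla f(e):=f(v)-f(u),\quad |\nabla f|(v):=\max_{u\sim v}|f(u)-f(v)|,\quad \Delta f(v):=\sum_{u\sim v}w(\{u,v\})(f(u)-f(v)).$$

Let $h:H\to[0,1]$ be harmonic off the terminals, with $h(H^-)=0$ and $h(H^+)=1$. We orient each edge of $H$ so that $\nabla h(e)\ge0$, and copy $h$ and the orientation to every link. Sums over $e$ run over these oriented edges.

A function $f$ on $\Z^d$ is always extended to $G$ by
$$f(v):=(1-h(v))f(J^-)+h(v)f(J^+),\qquad v\in J.$$
Since links have unit effective conductance, $\Delta f$ then vanishes off $\Z^d$. On $\Z^d$ it equals the lattice Laplacian $\sum_{\|y-x\|=1}(f(y)-f(x))$.

\subsection{Green functions and electrical networks}
Let $g:\Z^d\to\R$ be the usual solution of $\Delta g=-\ind_0$. It is a multiple of the Green function if $d\ge3$, and a negative multiple of the potential kernel if $d=2$. Then $g(0)-g(e_1)=1/(2d)$. By \cite[Theorems 4.3.1 and 4.4.4]{LL},
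\begin{equation}\label{gradg}
g(x+e_i)-g(x)=-\KK_i(x)+O(\|x\|^{-d}),\qquad\text{where }\KK(x):=\frac{x}{s_d\|x\|^d}
\end{equation}
and $s_d$ is the area of the unit sphere.

For a non-terminal vertex $v$ of a link $J$, let $\gamma_v$ be the function which vanishes off the non-terminal vertices of $J$ and satisfies $\Delta\gamma_v=-\ind_v$ on them. For terminals set $\gamma_v:=0$. The walk started at $v$ hits $J^+$ before $J^-$ with probability $h(v)$, so
$$\Delta\gamma_v=-\ind_v+(1-h(v))\ind_{J^-}+h(v)\ind_{J^+}.$$
Therefore
\begin{equation}\label{gv}
g_v:=(1-h(v))\,g(\cdot-J^-)+h(v)\,g(\cdot-J^+)+\gamma_v
\end{equation}
satisfies $\Delta g_v=-\ind_v$ and $|\nabla g_v|(u)\le C(1+\dist(u,v))^{1-d}$. For $u$ and $v$ in the same link,
\begin{equation}\label{guv}
g_v(u)=g_u(v)=g(0)-\frac{h(u)(1-h(v))+h(v)(1-h(u))}{2d}+\gamma_v(u).
\end{equation}
For an edge $e=(u,v)$, define
\begin{equation}\label{mu}
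\kappa(e):=w(e)\big(g_u(u)+g_v(v)-2g_u(v)\big),\qquad \mu(e):=\frac{w(e)\big(g_v(v)-g_u(u)\big)}{2-\kappa(e)} .
\end{equation}
The number $\kappa(e)$ is $w(e)$ times the effective resistance between $u$ and $v$, so it lies in $[0,1]$. By \eqref{guv}, both $\kappa(e)$ and $\mu(e)$ depend only on $d$ and on the position of $e$ in $H$. We will see that $\mu(e)$ is the mean direction of the first crossing of $e$ by a walk coming from far away.

\subsection{Localized test functions}

\begin{lemma}\label{lem:dipole}
There is a constant $C_1$ such that for all large $R$ and every edge $e=(u,v)$ the following holds. There are functions $\psi_e^+$ and $\psi_e^-$, bounded by $C_R$ and vanishing at distance more than $CR$ from $e$, such that
\begin{equation}\label{dip1}
\Delta\psi_e^\pm\ \ge\ w(e)\Big(\pm(\ind_u-\ind_v)-\frac{C_1}R\ind_u\Big)
\end{equation}
everywhere. Moreover, up to errors $O(\log R/R)$,
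\begin{equation}\label{dip2}
\pm\psi_e^\pm(v)=\Big(1-\frac{\kappa(e)}2\Big)\mu(e)+\frac{\kappa(e)}2,\qquad
\pm\psi_e^\pm(u)=\Big(1-\frac{\kappa(e)}2\Big)\mu(e)-\frac{\kappa(e)}2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $J$ be the link containing $e$, and let $D:=\{x\in\Z^d:\|x-J^-\|<R\}$. Define $g^D_u$ and $g^D_v$ as in \eqref{gv}, with the Green function of $\Z^d$ killed outside $D$ in place of $g$. Then
$$\Delta g_u^D=-\ind_u+\omega_u,\qquad \omega_u:=(1-h(u))\,\omega(J^-,\cdot)+h(u)\,\omega(J^+,\cdot),$$
where $\omega(x,\cdot)$ is the exit distribution from $D$ of simple random walk started at $x$. The same holds for $v$.

For each $z$, the function $\omega(\cdot,z)$ is nonnegative and harmonic in $D$. The difference estimate and the Harnack inequality \cite[Theorems 6.3.8 and 6.3.9]{LL} give
$$|\omega(J^+,z)-\omega(J^-,z)|\le \frac CR\,\omega(J^-,z).$$
Hence $|\omega_v-\omega_u|\le C_1\omega_u/R$ for a suitable $C_1$, and \eqref{dip1} holds for
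$$\psi^\pm_e:=w(e)\Big(\pm(g_v^D-g_u^D)+\frac{C_1}R\,g_u^D\Big).$$

The function $(g_v-g_u)-(g_v^D-g_u^D)$ is harmonic in $D$, with boundary values $O(1/R)$. Also $0\le g^D_u\le C\log R$. Thus $\pm\psi_e^\pm=w(e)(g_v-g_u)+O(\log R/R)$ at $u$ and at $v$. By \eqref{mu}, this is \eqref{dip2}.
\end{proof}

\begin{lemma}\label{lem:cutoff}
For every vertex $v$ and integer $s\ge8$, there is a function $g_{v,s}$ with
$$|g_{v,s}|\le C\log s,\qquad |\nabla g_{v,s}|(u)\le C(1+\dist(u,v))^{1-d},\qquad|\Delta g_{v,s}+\ind_v|\le Cs^{-d},$$
and such that $|\nabla g_{v,s}|(u)=0$ whenever $|u|<|v|-s$.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth function on $\R^d$ which equals $1$ on $\{|\xi|\le1/4\}$ and $0$ on $\{|\xi|\ge1/2\}$. In \eqref{gv}, replace $g(x)$ by $\chi(x/s)(g(x)-g(se_1))$. By \eqref{gradg}, where $\chi(\cdot/s)$ varies the second factor is $O(s^{2-d})$ and its gradient is $O(s^{1-d})$. The bounds follow.
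\end{proof}

\section{Ratchets}\label{sec:ratchet}

For an edge $e$ of $H$, set
$$b(e):=\nabla h(e)\,\mu(e),\qquad\text{and let}\qquad\beta:=\sum_{e\in H}b(e).$$
Thus $\beta$ measures the mean outward orientation of the first crossings in a fully explored link. We also need a sign for links which are only partly explored, whatever the reason the walk stopped exploring them. The next definition provides it.

\begin{definition}\label{def:ratchet}
The pattern $H$ is a \emph{ratchet} if, for some integer $k_0$, its edges can be partitioned into blocks such that each block $\mathsf B$ has a nonempty set $S$ of vertices of $H$ and a number $p\in(0,1]$ with the following properties.
\begin{enumerate}
\item[(a)] Every $e\in\mathsf B$ with $b(e)<0$ has an endpoint in $S$.
\item[(b)] In every link, and for every $e\in\mathsf B$ with $b(e)>0$, the unreinforced walk on $G$ started at any vertex of $S$ crosses $e$ within $k_0$ steps with probability at least $p$.
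\item[(c)] $p\sum_{e\in\mathsf B}b(e)_+>\sum_{e\in\mathsf B}b(e)_-$.
\end{enumerate}
\end{definition}

Condition (c) implies $\beta>0$.

\begin{proposition}\label{prop:examples}
Let $d\ge2$. The path $H^-\sim m\sim H^+$, with weights in the ratio $4:1$, is a ratchet. There is also a ratchet which is a simple graph with equal weights.
\end{proposition}

\begin{proof}
For the path, the normalized weights are $5$ and $5/4$. Thus $h(m)=1/5$ and $\gamma_m(m)=4/25$. Formulas \eqref{guv} and \eqref{mu} give
$$b(H^-,m)=\frac{4(d-1)}{5(6d-1)},\qquad b(m,H^+)=-\frac{4(d-1)}{5(9d-4)} .$$
Take a single block, with $S=\{m\}$, $k_0=1$ and $p=4/5$. Then (a) and (b) hold. Condition (c) reads $4(9d-4)>5(6d-1)$, which is true for $d\ge2$.

For the second example, call \emph{branch} the graph formed by a triangle $t,x,y$ and one more edge $\{y,t'\}$. Its ends are $t$ and $t'$. A \emph{stage} consists of $K$ branches in parallel between the same two ends. Let $H$ consist of $M$ stages in series, each with its end $t$ on the side of $H^-$. The quantities $\kappa$ and $\mu$ are invariant under scaling of the weights, so we compute with unit weights.

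The voltage $\hat h$ across a branch, with $\hat h(t)=0$ and $\hat h(t')=1$, satisfies $\hat h(x)=1/5$ and $\hat h(y)=2/5$. The Green function $\Gamma$ of a branch killed at its ends is given by
$$\Gamma(x,x)=3/5,\qquad\Gamma(y,y)=2/5,\qquad\Gamma(x,y)=1/5.$$
For $u,v$ in one branch, $g_v(u)-\Gamma(u,v)$ is a convex combination of the four numbers $g_{z}(z')$ with $z,z'\in\{t,t'\}$. By \eqref{guv}, these four numbers differ by at most twice the resistance $5/(3K)$ of a stage. So, up to errors $O(1/K)$ which are uniform in $M$ and in the stage, we may compute \eqref{mu} with $\Gamma$. Since $\nabla h=\nabla\hat h/M$, we obtain
$$\begin{array}{c|cccc}
e&(t,x)&(x,y)&(t,y)&(y,t')\\ \hline
\nabla\hat h(e)&1/5&1/5&2/5&3/5\\
\kappa(e)&3/5&3/5&2/5&2/5\\
\mu(e)&3/7&-1/7&1/4&-1/4\\
M\,b(e)&3/35&-1/35&1/10&-3/20
\end{array}$$
The last row sums to $1/140$. Fix $K$ so large that in every stage $\sum b(e)\ge K/(200M)$ and $\sum|b(e)|\le K/M$. Take the stages as blocks, and let $S$ contain all vertices of the stage. Then (a) holds, and (c) holds with $p=0.999$.

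It remains to check (b). If $M>2k+1$, the part of $G$ within $k$ stages of a given stage is a piece of a star with $2d$ arms. It belongs to a finite list of graphs which does not depend on $M$. The effective resistance from the stage to the boundary of this piece is at least $c_Kk$. Hence a walk started in the stage crosses a prescribed edge of the stage before reaching that boundary with probability at least $1-C_K/k$. We get (b) by choosing $k$, then $k_0$, then $M$.
\end{proof}

\section{Drift and local time estimates}\label{sec:estimates}

From now on $H$ is a ratchet and $X$ is the ORRW on $G$. We say that events indexed by $n$ hold \emph{with overwhelming probability} (w.o.p.) if their probabilities are at least $1-\exp(-c'\log^2n)$ for $n\ge n_0$. Here $c'>0$ and $n_0$ may depend on $\delta$ and on the precision $\eta$ used below, but not on other deterministic parameters such as vertices, radii or weight functions. Polynomially many such events hold simultaneously w.o.p. By Borel--Cantelli, they then hold almost surely for all large $n$.

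\subsection{Martingales}

\begin{lemma}\label{lem:hoeffding}
Suppose that $Y_k$ is $\FF_{k+1}$-measurable, that $\E[Y_k\mid\FF_k]\ge0$, and that $|Y_k|\le y_k$, where the $y_k$ are $\FF_k$-measurable and bounded by a constant. Then w.o.p.
$$\sum_{k<n}Y_k\ \ge\ -\Big(1+\sum_{k<n}y_k^2\Big)^{1/2}\log n .$$
The same holds for any other filtration.
\end{lemma}

\begin{proof}
For $\lambda>0$, the process $\exp(-\lambda\sum_{k<n}Y_k-\frac{\lambda^2}2\sum_{k<n}y_k^2)$ is a supermartingale, by Hoeffding's lemma. So the event $\{\sum Y_k\le-\sqrt j\log n,\ \sum y_k^2\le j\}$ has probability at most $\exp(-\frac12\log^2n)$. Sum over the $O(n)$ relevant integers $j\ge1$.
\end{proof}

Let $\theta_n(e):=0$ if $e\notin E_n$. Otherwise let $\theta_n(e):=1$ if the first crossing of $e$ followed its orientation, and $\theta_n(e):=-1$ if it did not. Let $I_k:=\1{\{X_k,X_{k+1}\}\notin E_k}$. Define
$$Z_n(J):=\sum_{e\in J}\nabla h(e)\,\theta_n(e),\qquad B_n(J):=\sum_{e\in J}b(e)\1{e\in E_n},\qquad
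\Lambda_n(v):=\sum_{k<n}\frac{1+\delta}{W_k}\1{X_k=v}.$$
Note that
\begin{equation}\label{LLambda}
\Lambda_n(v)=(1+O(|\delta|))\,L_n(v)/\pi(v),\qquad cL_n(v)\le\Lambda_n(v)\le CL_n(v).
\end{equation}

\begin{lemma}\label{lem:mart}
For every function $f$ on $G$,
\begin{equation}\label{onestep}
\E\big[(1+\delta I_k)(f(X_{k+1})-f(X_k))\mid\FF_k\big]=\frac{1+\delta}{W_k}\,\Delta f(X_k).
\end{equation}
Consequently,
\begin{equation}\label{mart}
M_n^f:=f(X_n)-f(X_0)+\delta\sum_e\nabla f(e)\,\theta_n(e)-\sum_v\Delta f(v)\,\Lambda_n(v)
\end{equation}
is a martingale. If $|\nabla f|\le C$, then w.o.p.
\begin{equation}\label{martbound}
|M^f_n|\le C\Big(1+\sum_vL_n(v)\,|\nabla f|(v)^2\Big)^{1/2}\log n.
\end{equation}
\end{lemma}

\begin{proof}
For an edge $e$ at $X_k$, the transition probability times the factor $1+\delta I_k$ equals $(1+\delta)w(e)/W_k$, whether or not $e\in E_k$. This proves \eqref{onestep}, and summing over $k$ gives \eqref{mart}. The increments are bounded by $C|\nabla f|(X_k)$, so Lemma \ref{lem:hoeffding} gives \eqref{martbound}.
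\end{proof}

When $f$ is extended from $\Z^d$, the first sum in \eqref{mart} equals $\sum_J(f(J^+)-f(J^-))Z_n(J)$. For $\delta>0$, a positive value of $Z_n(J)$ therefore acts as a drift towards $J^-$.

To localize our estimates, define for $t\in\R$
$$V_n(t):=\#\{x\in\RR_n\cap\Z^d:|x|\ge t\},\quad T_n(t):=\#\{k<n:|X_k|\ge t\},\quad\Lambda_n^*(t):=\max_{|v|\ge t}\Lambda_n(v),$$
and let $N_n:=V_n(0)$. A link can only be entered through a terminal. Hence at most $CV_n(t)$ vertices with $|v|\ge t$ have been visited, and at most $CV_n(t)$ edges have been crossed in links with $|J|\ge t$. In particular,
\begin{equation}\label{TVL}
T_n(t)\le CV_n(t)\Lambda^*_n(t).
\end{equation}

\subsection{The direction of first crossings}

Set $\EE_n(t):=(1+T_n(t-\log n))^{1/2}\log^2n$. This term will absorb all martingale fluctuations.

\begin{proposition}\label{prop:drift}
There is $c_0>0$ such that for every $\eta>0$ the following holds when $|\delta|$ is small enough. Let $t\ge0$, and let $a$ be a deterministic function from the set of links to $[0,1]$ with $a(J)=0$ for $|J|<t$. Then w.o.p.
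\begin{align}
\Big|\sum_Ja(J)\big(Z_n(J)-B_n(J)\big)\Big|&\ \le\ \eta\,V_n(t-\log n)+\EE_n(t),\label{R1}\\
\sum_Ja(J)B_n(J)&\ \ge\ c_0\sum_Ja(J)\1{J^-\in\RR_n}-\EE_n(t).\label{R2}
\end{align}
\end{proposition}

\begin{proof}
We begin with \eqref{R1}. Fix a large $R$ and a sign $\pm$. For an edge $e=(u,v)$, let $\psi=\psi_e^\pm$ be given by Lemma \ref{lem:dipole}, and let $\xi_k:=\theta_{k+1}(e)-\theta_k(e)$. On the event $\{e\notin E_k\}$,
$$\E[\xi_k\mid\FF_k]=\frac{w(e)}{W_k}(\ind_u-\ind_v)(X_k),\qquad\E[\,|\xi_k|\mid\FF_k]=\frac{w(e)}{W_k}(\ind_u+\ind_v)(X_k).$$
On the complementary event, $\xi_k=0$. By \eqref{onestep} and \eqref{dip1}, the variable
$$Y_k(e):=\1{e\notin E_k}(1+\delta I_k)\big(\psi(X_{k+1})-\psi(X_k)\big)-(1+\delta)\Big(\pm\xi_k-\frac{C_1}R|\xi_k|\Big)$$
thus has nonnegative conditional mean given $\FF_k$.

When we sum over $k<n$, the increments of $\psi$ telescope up to time $n$ or to the first crossing of $e$, whichever comes first. Just after that crossing the walk is at $v$ if $\theta_n(e)=1$, and at $u$ if $\theta_n(e)=-1$. By \eqref{dip2}, the value of $\psi$ there is
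$$\pm\Big[\Big(1-\frac{\kappa(e)}2\Big)\mu(e)+\frac{\kappa(e)}2\,\theta_n(e)\Big]+O\Big(\frac{\log R}R\Big).$$
It follows that
\begin{equation}\label{sumY}
\sum_{k<n}Y_k(e)=\pm\Big(1-\frac{\kappa(e)}2\Big)\big(\mu(e)\1{e\in E_n}-\theta_n(e)\big)+\mathrm{err}(e),
\end{equation}
where
$$|\mathrm{err}(e)|\le C\Big(\frac{\log R}R+|\delta|\Big)\1{e\in E_n}+|\psi(X_0)|+|\psi(X_n)|+|\delta|\sum_{k<n}I_k\,|\nabla\psi|(X_k).$$

Multiply \eqref{sumY} by $a(J)\nabla h(e)/(1-\kappa(e)/2)\in[0,2]$, where $J$ is the link of $e$, and sum over $e$. The main terms add up to $\mp\sum_Ja(J)(Z_n(J)-B_n(J))$.

A given vertex is within distance $CR$ of at most $C_R$ edges. Hence the error terms add up to at most
$$\Big(C\frac{\log R}R+C_R|\delta|\Big)V_n(t-CR)+C_R .$$
For the same reason, the weighted sum of the $Y_k(e)$ over $e$ is bounded by $C_R\1{|X_k|\ge t-CR}$. By Lemma \ref{lem:hoeffding}, the sum of the left-hand sides is then at least $-\EE_n(t)/2$ w.o.p. Choosing first $R$ large and then $|\delta|$ small, and using both signs, we obtain \eqref{R1}.

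We turn to \eqref{R2}. Write $S_J$ and $e_J$ for the copies in $J$ of a vertex set $S$ and an edge $e$ of $H$. Suppose that the unreinforced walk, started anywhere in $S_J$, crosses $e_J$ within $k_0$ steps with probability at least $p$, for every $J$. We claim that, with $p':=(1-|\delta|)^{k_0}p$, w.o.p.
\begin{equation}\label{trigger}
\sum_Ja(J)\1{e_J\in E_n}\ \ge\ p'\sum_Ja(J)\1{S_J\cap\RR_n\ne\emptyset}-C(1+T_n(t))^{1/2}\log n .
\end{equation}

To see this, for $k\le n-k_0$ let $Y_k$ be the sum of $a(J)(\1{e_J\in E_{k+k_0}}-p')$ over the links $J$ such that $S_J$ is first visited at time $k$. Each transition probability of the ORRW is at least $1-|\delta|$ times the unreinforced one, so $\E[Y_k\mid\FF_k]\ge0$. Moreover $Y_k$ is $\FF_{k+k_0}$-measurable, and $|Y_k|\le C\1{|X_k|\ge t}$. Apply Lemma \ref{lem:hoeffding} along each residue class modulo $k_0$. The links for which $S_J$ is first visited after time $n-k_0$ contribute $O(1)$. This proves \eqref{trigger}.

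Now consider a block of the ratchet. For its edges with $b(e)>0$ we use \eqref{trigger}. For those with $b(e)<0$, condition (a) gives $\1{e_J\in E_n}\le\1{S_J\cap\RR_n\neq\emptyset}$. By (c), when $|\delta|$ is small, the block contributes to $\sum_Ja(J)B_n(J)$ at least
$$c\sum_Ja(J)\1{S_J\cap\RR_n\ne\emptyset}-C(1+T_n(t))^{1/2}\log n .$$
Finally, apply \eqref{trigger} once more, with the set $\{H^-\}$, an edge having an endpoint in $S$, and a number of steps depending only on $H$. It shows that the last sum is at least $c\sum_Ja(J)\1{J^-\in\RR_n}$, up to an error of the same form. This gives \eqref{R2}.
\end{proof}

\subsection{Local times and the volume of the range}

\begin{lemma}\label{lem:localtime}
The following statements hold w.o.p.
\begin{enumerate}
\item[(i)] For all $v$ with $|v|\le n$,
$$\Big|\Lambda_n(v)+\delta\sum_e\nabla g_v(e)\,\theta_n(e)\Big|\le(1+\Lambda_n^*(0))^{1/2}\log^2n .$$
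\item[(ii)] For all integers $0\le t\le n$ and $8\le s\le n$,
$$\Lambda^*_n(t+s)\le Cs^{-d}\,T_n(t)+C|\delta|V_n(t)^{1/d}+(1+\Lambda^*_n(t))^{1/2}\log^2n.$$
\item[(iii)] If $\Lambda_n(v)\ge\log^2n$, then all edges at $v$ belong to $E_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take $f=g_v$ in \eqref{mart}. We have $|g_v(X_n)-g_v(X_0)|\le C\log n$. Also
$$\sum_uL_n(u)|\nabla g_v|(u)^2\le C\Lambda_n^*(0)\log n,$$
so the claim follows from \eqref{martbound}.

For (ii), take $f=g_{v,s}$ with $t+s\le|v|\le n$. By Lemma \ref{lem:cutoff}, only vertices with $|u|\ge t$ contribute to the sums in \eqref{mart} and \eqref{martbound}. We argue as before. The function $\Delta g_{v,s}+\ind_v$ contributes at most $Cs^{-d}T_n(t)$. The sum of $(1+\dist(u,v))^{1-d}$ over any set of $j$ vertices $u$ is at most $Cj^{1/d}$. Hence the first crossings contribute at most $C|\delta|V_n(t)^{1/d}$.

For (iii), note that at each visit to $v$, a given edge at $v$ is crossed with conditional probability at least $c$. Then take a union bound over the edges within distance $n$ of the origin.
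\end{proof}

By (i) and the same bound on sums of $(1+\dist(u,v))^{1-d}$, w.o.p.
\begin{equation}\label{Lstar}
\Lambda_n^*(0)\le C|\delta|N_n^{1/d}+C\log^4n .
\end{equation}
Since $n\le CN_n\Lambda^*_n(0)$, we deduce that for $\delta\neq0$, w.o.p.
\begin{equation}\label{lower}
N_n\ge c\,(n/|\delta|)^{d/(d+1)} .
\end{equation}
This is the analogue of the lower bound of \cite{BP}. The upper bounds come from the inward drift.

\begin{lemma}\label{lem:volume}
Let $\eta>0$, and let $\delta>0$ be small enough. Then w.o.p., for all integers $0\le t\le n$ and $1\le s\le n$,
$$V_n(t+2ds)\ \le\ C\eta\,V_n(t-\log n)+\frac{C\,T_n(t)}{\delta s}+\frac C\delta\,\EE_n(t).$$
\end{lemma}

\begin{proof}
We use a smoothed version of $(|x|-t)_+$. For $j\in\Z$ let $\varphi(j):=\sum_{0\le i<|j|}\min(1,i/s)$, and let $\Psi(x):=\sum_{i=1}^d\varphi(x_i)$. Then $|x|-ds\le\Psi(x)\le|x|$. Let $\chi$ vanish on $(-\infty,0]$, with $\chi'(y)=\min(1,y/s)$ for $y\ge0$. Put $f:=\chi(\Psi-t)$ and $a(J):=f(J^+)-f(J^-)$.

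Then $f\ge0$, $f(0)=0$, and $\Delta f\le C/s$. Also $a(J)\in[0,1]$, and $a(J)=0$ when $|J|<t$. Hence \eqref{mart} and \eqref{martbound} give, w.o.p.,
$$\delta\sum_Ja(J)Z_n(J)\le CT_n(t)/s+\EE_n(t).$$
If $x\in\Z^d$ and $|x|\ge t+2ds$, then $\Psi(x)-t\ge s$ and some coordinate satisfies $|x_i|\ge s$. So there is a link with $J^-=x$ and $a(J)=1$. Proposition \ref{prop:drift} therefore bounds $\sum_Ja(J)Z_n(J)$ from below by $c_0V_n(t+2ds)-\eta V_n(t-\log n)-2\EE_n(t)$, and the lemma follows.
\end{proof}

The next result gives the correct orders of magnitude. It also shows that if both the range and the local times are small outside some ball, then the walk has not gone much beyond that ball. Set
$$q_n(t):=V_n(t)^{1/d}+\Lambda^*_n(t)/\delta .$$

\begin{proposition}\label{prop:coarse}
If $\delta>0$ is small enough, then w.o.p. $q_n(0)\le Cr_n$, and for every integer $0\le t\le2r_n$,
\begin{equation}\label{tentacle}
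\max_{k\le n}|X_k|\ \le\ t+Cq_n(t)+\log^{5d}n .
\end{equation}
In particular $\max_{k\le n}|X_k|\le Cr_n$. The constants $C$ do not depend on $\delta$.
\end{proposition}

\begin{proof}
Recall that $n/\delta$ is a constant multiple of $r_n^{d+1}$. Since $d\ge2$, we have $\sqrt n\log^2n=o(r_n^d)$. Lemma \ref{lem:volume} with $t=0$ and $s=\lceil r_n\rceil$ gives $N_n\le Cr_n^d+C\eta N_n$ for large $n$. For small $\eta$ this yields $N_n\le Cr_n^d$. Then \eqref{Lstar} gives $q_n(0)\le Cr_n$.

Now let $t=O(r_n)$ be an integer such that $q:=q_n(t)\ge\log^5n$. Let $s:=\lceil Aq\rceil$, where $A$ is a large constant. By \eqref{TVL}, $T_n(t)\le C\delta q^{d+1}$. As $s\ge\log n$, we get
$$\EE_n(t+s)\le Cq^{(d+1)/2}\log^2n=o(q^d).$$
Lemma \ref{lem:volume}, applied at $t+s$, shows that $t_1:=t+(2d+1)s$ satisfies
$$V_n(t_1)\le C(\eta+1/A)\,q^d$$
for large $n$. Lemma \ref{lem:localtime}(ii), applied at $t_1$, then gives
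$$\Lambda^*_n(t_1+s)/\delta\le\big(CA^{-d}+C(\eta+1/A)^{1/d}+o(1)\big)\,q .$$
If $A$ is large and $\eta$ is small, depending only on $d$ and $H$, these two bounds imply
$$q_n\big(t+(2d+2)s\big)\le q/2.$$

Start from $t\le2r_n$ and repeat this step until $q_n$ drops below $\log^5n$. The lengths of the steps decay geometrically, so we reach some $t'\le t+Cq_n(t)$ with $V_n(t')\le\log^{5d}n$. The set $\RR_n\cap\Z^d$ is connected in $\Z^d$ and contains the origin. It therefore contains no point of norm larger than $t'+V_n(t')$. This proves \eqref{tentacle}.
\end{proof}

\section{Proofs of Theorems \ref{theo1} and \ref{theo2}}\label{sec:proofs}

\begin{proof}[{\bf Proof of Theorem \ref{theo2}}]
It is enough to prove the following statement. For every $\varepsilon>0$ and all sufficiently small $\delta>0$, almost surely for all large $n$,
\begin{equation}\label{goal}
\max_v\big|\Lambda_n(v)-\beta\delta(r_n-|v|)_+\big|\le\varepsilon\delta r_n\qquad\text{and}\qquad V_n(r_n)\le\varepsilon r_n^d .
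\end{equation}
Indeed, by \eqref{LLambda}, the first bound gives the estimate on $L_n$ and the inner inclusion, after adjusting $\varepsilon$. The two bounds together give $q_n(\lceil r_n\rceil)\le(\varepsilon^{1/d}+\varepsilon)r_n$. The outer inclusion then follows from \eqref{tentacle}.

Suppose that \eqref{goal} fails for some $\varepsilon$. Then there is a sequence $\delta_j\downarrow0$ such that, for each $j$, with positive probability it fails for infinitely many $n$. Passing to a subsequence, we may assume that Proposition \ref{prop:drift} applies to $\delta_j$ with $\eta=1/j$.

Let $J(x,i)$ be the link which replaces the edge $\{x,x+e_i\}$. Enumerate the boxes of $\R^d$ with rational corners. For each $j$, choose a trajectory and a time $n=n_j$ at which \eqref{goal} fails and, with $r=r_n$ and $\delta=\delta_j$:
\begin{itemize}
\item the conclusions of Lemma \ref{lem:localtime} and Proposition \ref{prop:coarse} hold;
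\item \eqref{R1} and \eqref{R2} hold with $t=0$ when $a$ is the indicator of $\{J(x,i):x/r\in Q\}$, for each $i\le d$ and each of the first $j$ boxes $Q$;
\item $n\ge jr$, $\ \EE_n(0)\le r^d/j$, and $(1+\Lambda^*_n(0))^{1/2}\log^2n\le\delta r/j$.
\end{itemize}
This is possible because each requirement holds almost surely for all large $n$. The rest of the argument is deterministic.

\emph{Passing to the limit.} For $\xi\in\R^d$ and $x=\lfloor r\xi\rfloor$, define
$$\nu^j(\xi):=\1{x\in\RR_n},\qquad F^j_i(\xi):=\begin{cases}Z_n(J(x,i))&\text{if }x_i\ge0,\\-Z_n(J(x,i))&\text{if }x_i<0.\end{cases}$$
These functions are uniformly bounded. By Proposition \ref{prop:coarse}, they are supported in a fixed ball. Along a subsequence they converge weakly-$*$ in $L^\infty$ to a function $\nu\ge0$ and a vector field $F$.

By Lemma \ref{lem:localtime}(i), \eqref{gv} and \eqref{gradg}, for $v$ in a link adjacent to $\lfloor r\xi\rfloor$,
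$$\frac{\Lambda_n(v)}{\delta r}=\int\KK(\zeta-\xi)\cdot F^j(\zeta)\,d\zeta+o(1),$$
uniformly for $\xi$ in compact sets. The remainder in \eqref{gradg} and the passage from sums to integrals contribute $O(\log r/r)$ here. Since $\KK$ is locally integrable, the integrals are equicontinuous in $\xi$. Hence the rescaled local times converge, locally uniformly, to the continuous function
$$\ell(\xi):=\int\KK(\zeta-\xi)\cdot F(\zeta)\,d\zeta .$$
Being a limit of rescaled local times, $\ell$ is nonnegative and compactly supported. Since $\KK$ is the gradient of the fundamental solution of the Laplacian, $-\nabla\ell$ is the orthogonal projection of $F$ onto gradients in $L^2$. So $\ell\in H^1(\R^d)$, and the compactly supported field $\nabla\ell+F$ is divergence free.

Let $\sigma(\xi):=(\operatorname{sign}\xi_1,\dots,\operatorname{sign}\xi_d)$, which is the gradient of $|\xi|$. We have $N_n\le Cr^d$ and $\eta\to0$. So \eqref{R1} and \eqref{R2} give $\int_Q\sigma_iF_i\ge c_0\int_Q\nu$ for every rational box $Q$. Therefore
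\begin{equation}\label{lim1}
\sigma_iF_i\ge c_0\,\nu\quad\text{almost everywhere, for }1\le i\le d.
\end{equation}
If the closure of $Q$ lies in $\{\ell>0\}$, then for large $j$ all edges of the corresponding links have been crossed, by Lemma \ref{lem:localtime}(iii). Thus $B_n(J)=\beta$ for these links, and \eqref{R1} gives $\int_Q\sigma_iF_i=\beta\operatorname{vol}(Q)$. Therefore
\begin{equation}\label{lim2}
F=\beta\sigma\quad\text{almost everywhere on }\{\ell>0\}.
\end{equation}

\emph{Identifying the limit.} Test the divergence free field $\nabla\ell+F$ against the function $\ell(\xi)+\beta|\xi|$. We use \eqref{lim2} on $\{\ell>0\}$, and the fact that $\nabla\ell=0$ almost everywhere on $\{\ell=0\}$. This gives
$$0=\int(\nabla\ell+F)\cdot(\nabla\ell+\beta\sigma)=\int_{\{\ell>0\}}\|\nabla\ell+\beta\sigma\|^2+\beta\int_{\{\ell=0\}}F\cdot\sigma .$$
By \eqref{lim1} both terms are nonnegative, so both vanish. Hence $\nu=0$ almost everywhere on $\{\ell=0\}$, and $\ell(\xi)+\beta|\xi|$ is constant on each connected component of the open set $\{\ell>0\}$.

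Call this constant $\beta\rho$ on a given component. The component is contained in the ball $\{|\xi|<\rho\}$. Its boundary, where $\ell=0$, is contained in the sphere $\{|\xi|=\rho\}$. So the component is the whole ball. In particular it contains the origin, and there is at most one component. We conclude that $\ell(\xi)=\beta(\rho-|\xi|)_+$ for some $\rho\ge0$.

It remains to find $\rho$. There are $d$ links per lattice site, and each contributes $2w(H)$ to $\sum_v\pi(v)$. Since $n=\sum_vL_n(v)$, \eqref{LLambda} gives
$$\frac n{\delta r^{d+1}}\ \longrightarrow\ 2d\,w(H)\int\ell\ =\ 2d\,w(H)\,\beta\,\frac{2^d\rho^{d+1}}{(d+1)!}.$$
Comparing with \eqref{rn}, we get $\rho=1$. Thus the rescaled local times converge uniformly to $\beta(1-|\xi|)_+$, and $V_n(r)/r^d\to\int_{\{|\xi|\ge1\}}\nu=0$. So \eqref{goal} holds at time $n_j$ for large $j$ in our subsequence, which is a contradiction.
\end{proof}

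\begin{proof}[{\bf Proof of Theorem \ref{theo1}}]
Let $H$ be the ratchet with equal weights given by Proposition \ref{prop:examples}, and let $G=G(d,H)$. This graph has bounded degree, and the inclusion of $\Z^d$ in $G$ is a rough isometry.

For small $\delta>0$, apply Theorem \ref{theo2} with $\varepsilon=\min(1,\beta)/2$. The inclusions give the bounds on $|\RR_n|$ and on the displacement. The estimate on local times gives $L_n(v)\to\infty$ for every $v$, which is recurrence.

For $\delta<0$ close to zero, apply \eqref{mart} to the extension of $f(x)=|x|$. Here $\Delta f\ge0$, and $f(J^+)-f(J^-)=1$ for every link. By Proposition \ref{prop:drift} with $a\equiv1$ and $\eta=c_0/2$, w.o.p.
$$f(X_n)\ \ge\ |\delta|\sum_JZ_n(J)-C\sqrt n\log n\ \ge\ \frac{c_0|\delta|}2N_n-C\sqrt n\log^2n .$$
By \eqref{lower} and since $d/(d+1)>1/2$, the right-hand side tends to infinity. So the walk is transient.
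\end{proof}

\section{The speed on $\Z^d$}\label{sec:speed}

In this section $X$ is the ORRW on $\Z^d$ with $d\ge2$ and $\delta>-1$. Constants depend on $d$ and $\delta$, and $X^{(i)}$ denotes the $i$-th coordinate. We adapt arguments of Kalikow \cite{Kal} and Zerner \cite{Zer} for random walks in random environments. The recurrence of each coordinate is due to Sellke \cite{Sel08} (see also \cite{Pem}). We need a version of it which is uniform in the environment, so we give a complete proof.

For a finite set $A$ of edges, let $\bP_A$ be the law of the walk started at $0$ with the edges of $A$ already reinforced. Let $\tau:=\inf\{n:X_n^{(1)}<0\}$.

\begin{lemma}\label{lem:exit}
For every $N$, we have $\sup_{|A|\le N}\bP_A[\tau>j]\to0$ as $j\to\infty$.
\end{lemma}

\begin{proof}
Let $A_0$ consist of the single edge $\{-e_1,0\}$, and let $p:=\bP_{A_0}[\tau=\infty]$. We first show that $p=0$. Suppose that $p>0$, and consider the walk with no edge initially reinforced.

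Let $\tau_m$ be the hitting time of the level $\{x_1=m\}$, for $m\ge1$. At that time, exactly one crossed edge touches the half-space $\{x_1\ge m\}$. So, until it leaves this half-space, the walk follows a translate of $\bP_{A_0}$. In particular it stays there forever with conditional probability $p$. By L\'evy's zero-one law, $X^{(1)}\to+\infty$ almost surely on the event $\{\sup X^{(1)}=\infty\}$.

The same holds for each coordinate and each sign. The transition probabilities are bounded below, so no coordinate stays bounded. Hence, almost surely, each coordinate tends to $+\infty$ or to $-\infty$. By symmetry, the event $\{\sup X^{(1)}=\infty\}$ has positive probability.

Now $\bP_{A_0}$ is invariant under $x_2\mapsto-x_2$. Therefore, given $\FF_{\tau_m}$ and on $\{\tau_m<\infty\}$, each of the events $\{X^{(2)}\to+\infty\}$ and $\{X^{(2)}\to-\infty\}$ has probability at least $p/2$. By L\'evy's law again, both occur on $\{\sup X^{(1)}=\infty\}$. This is absurd, so $p=0$.

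Let $|A|\le N$. Along a given path, the transition probabilities under $\bP_A$ and $\bP_{A_0}$ differ only at steps made from an endpoint of an edge of $A\cup A_0$ which the path has not yet crossed. At such a step they differ by a factor at most $C$, and one of these edges is crossed with probability at least $c$. So the number of such steps is stochastically dominated by a sum $S_N$ of $N+1$ independent geometric variables. For every $i$, it follows that
$$\bP_A[\tau>j]\le C^i\,\bP_{A_0}[\tau>j]+\bP[S_N>i].$$
Let $j\to\infty$, and then $i\to\infty$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{theo3}}]
Fix $k\ge1$. On $\{\tau_m<\infty\}$, consider the successive excursions of the walk in $\{x_1\ge m\}$, each of which starts at level $m$. If the first $i-1$ excursions have lengths at most $j_1,\dots,j_{i-1}$, then at the start of the $i$-th one at most $i+j_1+\dots+j_{i-1}$ crossed edges touch this half-space.

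By Lemma \ref{lem:exit}, we can thus choose $j_1,\dots,j_k$ inductively, independently of $m$ and of the past, with the following property. Given $\FF_{\tau_m}$, with probability at least $1/2$, for every $i\le k$ the $i$-th excursion has length at most $j_i$ if it takes place.

Let $L:=1+\max_ij_i$. Let $\chi_m$ be the indicator of the event that either $\tau_{m+L}=\infty$, or the walk makes at least $k$ steps from level $m$ to level $m-1$ before $\tau_{m+L}$. Then $\chi_m$ is $\FF_{\tau_{m+L}}$-measurable, and $\E[\chi_m\mid\FF_{\tau_m}]\ge1/2$. The law of large numbers for martingales, applied along each residue class modulo $L$, shows that almost surely
$$\liminf_{M\to\infty}\frac1M\sum_{m\le M}\chi_m\ge\frac12 .$$
Since $\tau_{M+L}\ge k\sum_{m\le M}\chi_m$, we get $\liminf_M\tau_M/M\ge k/2$. As $k$ is arbitrary, $\tau_M/M\to\infty$, and hence $\limsup_nX^{(1)}_n/n\le0$. By symmetry the same bound holds for $\pm X^{(i)}$ for every $i$, which concludes the proof.
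\end{proof}

\end{document}
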